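\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}

\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pr}{\operatorname{pr}}

\title{Set systems without weak delta-systems have subexponential size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak delta-system is a collection of sets in which every two members have the same number of common elements. Erd\H{o}s and Szemer\'edi asked in 1978 how many subsets of $[n]$ a set system can have if no $r$ of them form a weak delta-system. The previous upper bounds are exponential in $n$, with base $1.8367\ldots$ for $r=3$. We prove an upper bound of $\exp(O(r^{1/5}n^{9/10}\log^2 n))$. The exponential growth rate is therefore $1$ for every fixed $r$, and every code of positive rate contains $n^{1/2-o(1)}$ equidistant words. The proof counts pairs of sets. We show that, once a large set system has been pruned, a short list of intersection sizes controls the number of pairs with any other intersection size.
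\end{abstract}

\section{Introduction}

Write $\mP[n]$ for the collection of subsets of $[n]=\{1,\dots,n\}$. Distinct sets $a_1,\dots,a_r$ form a \emph{weak delta-system of size $r$} if $|a_i\cap a_j|$ takes the same value for all $i\ne j$. (In an ordinary delta-system, or sunflower, the intersections themselves must coincide.) Let $F(n,r)$ be the largest size of a set system $\mF\subset\mP[n]$ containing no weak delta-system of size $r$. We study $F(n,r)$ through the distribution of intersection sizes. For a non-empty system $\mF$, let
\[
p_\mF(t)=\frac{|\{(a,b)\in\mF\times\mF: |a\cap b|=t\}|}{|\mF|^2}.
\]
Given a set $L$ of integers, we call $\mF$ \emph{$L$-avoiding} if no two distinct members have an intersection whose size lies in $L$.

\subsection{Background}

Weak delta-systems were studied for uniform set systems by Erd\H{o}s, Milner and Rado~\cite{EMR}. Erd\H{o}s and Szemer\'edi~\cite{ES} posed the problem of estimating $F(n,r)$. They showed that $F(n,3)$ grows faster than any polynomial and conjectured that it is at most $(2-\varepsilon)^n$. Frankl and R\"odl~\cite{FR} proved this conjecture by means of their forbidden intersection theorem. For $r=3$, the sunflower theorem of Naslund and Sawin~\cite{NS} gives the base $3/2^{2/3}=1.889\ldots$, and Naslund~\cite{Nas} improved this to
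\[
F(n,3)\le(1.8367\ldots+o(1))^n .
\]
Kupavskii, Sagdeev and Zakharov~\cite{KSZ} obtained explicit exponential bounds for every fixed $r$. The lower bounds are much smaller. Refining a construction of R\"odl and Thoma~\cite{RT}, Kostochka and R\"odl~\cite{KR} showed that
\begin{equation}\label{eq:lower}
F(n,3)\ge \exp\big(c(n\log n)^{1/3}\big)
\end{equation}
for some $c>0$. These are the best bounds known to us, and they leave open whether $F(n,r)$ grows exponentially.

Our approach has a parallel in work of Gir\~ao and Snyder~\cite{GS}, who count the pairs in a system with a forbidden intersection size instead of counting its members. Extending the case $t=1$, due to Kaibel and Weltge~\cite{KW}, they proved that two systems in $\mP[n]$ with no cross-intersection of size $t$ have at most $\sum_{k<t}\binom nk2^{n-k}$ disjoint pairs. This is exactly the maximum when all sizes from $t$ upwards are forbidden. For uniform systems they showed that, after a negligible part has been discarded, the absence of the size $t$ forces the absence of all larger sizes. In their setting, as in ours, when one counts pairs and is allowed to prune, a short list of forbidden sizes does the work of a long one.

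\subsection{Our Results}

Our main result shows that $F(n,r)$ is subexponential.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge2$ and $r\ge3$,
\[
F(n,r)\le\exp\big(C\,r^{1/5}n^{9/10}\log^2n\big).
\]
\end{thm}

Hence $F(n,r)^{1/n}\to1$ for every fixed $r$. Together with~\eqref{eq:lower}, the theorem places $\log F(n,r)$ between two fixed powers of $n$ that are both less than $1$. It also has the following consequence for codes.

\begin{cor}\label{cor:codes}
For every integer $s\ge2$ and every $\varepsilon>0$ there is a $c>0$ such that, for large $n$, every subset of $[s]^n$ with at least $(1+\varepsilon)^n$ elements contains $\lfloor c\sqrt n/\log^{10}n\rfloor$ words whose pairwise Hamming distances are all equal.
\end{cor}

The main work lies in the next theorem, which applies to sparse systems and arbitrary lists of sizes.

\begin{thm}\label{thm:list}
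There is an $n_0$ such that the following holds for all integers $n\ge n_0$ and $1\le q\le n$. Every $L\subset\{0,\dots,n\}$ has a subset $L_0$, with $|L_0|\le5q^4\sqrt n\log^3n$, such that every $\mF\subset\mP[n]$ with $|\mF|\ge n^{100n/q}$ has a subsystem $\mA$ satisfying $|\mA|\ge e^{-80n/q}|\mF|$ and
\begin{equation}\label{eq:list}
p_\mA(t)\le\sum_{t'\in L_0}p_\mA(t')+n^{-2}\qquad\text{for all }t\in L.
\end{equation}
\end{thm}

Thus a large $L_0$-avoiding system has, after pruning, very few pairs with intersection size anywhere in $L$. The bound of~\cite{GS} quoted above is at least $2^n$, so it gives no information about systems with fewer than $2^{n/2}$ members. We therefore prove Theorem~\ref{thm:list} by a different, Fourier-analytic, argument.

To see the relevance to weak delta-systems, colour each pair of sets by the size of its intersection. The usual proof of Ramsey's theorem takes about $rn$ steps and loses a factor of $n$ in each, which is far too much. Taking $L=\{0,\dots,n\}$ in Theorem~\ref{thm:list}, we find that a polynomial proportion of the pairs always receives a colour from the short list $L_0$. Then $r|L_0|$ steps suffice. Counting pairs is essential here, since a bound on the size of $L_0$-avoiding systems alone would guarantee only a far smaller proportion.

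\subsection{Organization and Notation}

Section~\ref{sec:regular} contains the proof of Theorem~\ref{thm:list}, in a slightly stronger form. Theorem~\ref{thm:main} and Corollary~\ref{cor:codes} are deduced in Section~\ref{sec:weak}, and Section~\ref{sec:final} lists some questions. Apart from standard inequalities, we use only Dirichlet's approximation theorem and Bertrand's postulate.

We identify sets with vectors in $\{0,1\}^n$, so that $|a\cap b|=\ip ab$. For a vector $v$, the symbol $|v|$ denotes its Euclidean norm. Logarithms are natural, $\|\xi\|$ is the distance from $\xi\in\R$ to the nearest integer, and $\ee(\xi)=\exp(2\pi\mathrm i\xi)$. We write $\E_{b\in\mA}$ for the uniform average over $\mA$, and put
\[
\widehat p_\mA(\theta)=\sum_tp_\mA(t)\ee(\theta t)=\E_{a,b\in\mA}\,\ee(\theta\ip ab).
\]
For a finitely supported function $P:\Z^n\to\C$, let
\[
P^\theta(b)=\sum_yP(y)\ee(\theta\ip yb)\qquad\text{and}\qquad\widetilde P(y)=\overline{P(-y)}.
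\]
Then $(P*P')^\theta=P^\theta P'^\theta$ and $\widetilde P^{\,\theta}=\overline{P^\theta}$. Throughout, $n$ is larger than a suitable absolute constant $n_0$.

\section{Intersection sizes in regular set systems}\label{sec:regular}

In this section we prove Theorem~\ref{thm:list}. Fix an integer $q$ with $1\le q\le n$, and set
\[
w=\frac nq\ge1,\qquad m=\lceil q^2\log n\rceil,\qquad\beta=\frac{20}q,\qquad k_0=\frac{\sqrt n}{q^3\log^3n}.
\]

We begin with the pruning. Let $G\in\R^n$ have independent normal coordinates of mean $0$ and variance $m$. Let $J$ be uniform on $\{0,\dots,m-1\}$ and independent of $G$. For a non-empty system $\mB$ and an integer $j\ge0$, define the random variable
\[
Z_j(\mB)=2^{-j}\sum_{x_1,\dots,x_j\in\mB}\ \sum_{\sigma\in\{\pm1\}^j}\exp\Big(-\beta\Big|G-\sum_{i=1}^j\sigma_ix_i\Big|^2\Big),
\]
so that $Z_0(\mB)=e^{-\beta|G|^2}$. It measures how well signed sums of members of $\mB$ approximate $G$. Put
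\[
\Psi(\mB)=\E\log Z_J(\mB),\qquad\omega(\mB)=\frac2{m+1}\big(m\log|\mB|-\Psi(\mB)\big).
\]
We call a non-empty system $\mA$ \emph{regular} if $\omega(\mB)\le\omega(\mA)$ for all non-empty $\mB\subset\mA$. Equivalently,
\begin{equation}\label{eq:regular}
\Psi(\mB)\ge\Psi(\mA)-m\log\frac{|\mA|}{|\mB|}\qquad\text{for all non-empty }\mB\subset\mA.
\end{equation}

\begin{lem}\label{lem:weight}
Let $\mF\subset\mP[n]$ be non-empty.
\begin{enumerate}
\item[(i)] $\log|\mF|\le\omega(\mF)\le\log|\mF|+80w$.
\item[(ii)] If $\varnothing\ne\mB\subset\mF$, then $\omega(\mB)\ge\omega(\mF)-2\log(|\mF|/|\mB|)$.
\item[(iii)] $\mF$ has a regular subsystem $\mA$ with $\omega(\mA)\ge\omega(\mF)$.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly $Z_j(\mF)\le|\mF|^j$. The average of $|G-\sum_i\sigma_ix_i|^2$ over the signs is at most $|G|^2+jn$, so Jensen's inequality gives $\log Z_j(\mF)\ge j\log|\mF|-\beta(|G|^2+jn)$. Since $\E|G|^2=mn$ and $\beta n=20w$, we obtain
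\[
\frac{m-1}2\log|\mF|-40mw\le\Psi(\mF)\le\frac{m-1}2\log|\mF|,
\]
which gives (i). Part (ii) holds because $\Psi(\mB)\le\Psi(\mF)$. For (iii), take a non-empty subsystem on which $\omega$ is largest.
\end{proof}

We shall show that, for a large regular system $\mA$, the coefficient $\widehat p_\mA(\theta)$ is negligible unless $\theta$ is close to a rational with small denominator. Such rationals must be excluded: if all members of $\mA$ are unions of blocks from a fixed partition into sets of size $v$, then $\widehat p_\mA(1/v)=1$.

\subsection{Absorbing a shift}

The distribution of a sum of many random members of $\mA$ has a substantial overlap with its translate by one more member. The next lemma uses this to pass from the frequency $\theta$ to a multiple $k\theta$. It is related in spirit to the almost-periodicity method of Croot and Sisask~\cite{CS}, and to the use of iterated sums inside the large spectrum by Ben-Sasson, Lovett and Ron-Zewi~\cite{BLR}.

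\begin{lem}\label{lem:absorb}
Let $\mA\subset\mP[n]$ be non-empty, let $k$ be a positive integer, and suppose that $|\widehat p_\mA(\theta)|\ge n^{-4}$. Then there are a finitely supported probability distribution $R$ on $\Z^n$ and functions $Q_x:\Z^n\to\C$, for $x\in\mA$, such that
\begin{enumerate}
\item[(i)] $|Q_x(y)|\le R(y-\sigma kx)$ for all $x\in\mA$, $y\in\Z^n$ and $\sigma\in\{\pm1\}$;
\item[(ii)] $Q_x^\theta(b)$ is real and lies in $[0,1]$ for all $x,b\in\mA$;
\item[(iii)] $\E_{x,b\in\mA}Q_x^\theta(b)\ge\frac12n^{-10k\sqrt n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M=\lceil\sqrt n\rceil$, and let $f_j$ be the distribution of the sum of $j$ independent uniformly random members of $\mA$. Put
\[
h_x(y)=\min\{f_M(y),\,f_{M-1}(y-x)\}.
\]

\begin{claim}\label{claim:overlap}
For every $y\in\Z^n$ we have $\E_{x\in\mA}h_x(y)\ge\frac12f_M(y)^{1+1/M}$.
\end{claim}

\begin{proof}
We may assume that $f_M(y)>0$. Choose uniformly one of the $|\mA|^Mf_M(y)$ sequences in $\mA^M$ with sum $y$. Each term of this sequence has the distribution
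\[
\nu(x)=\frac{f_{M-1}(y-x)}{|\mA|f_M(y)}.
\]
By subadditivity of the Shannon entropy $H$, we have $H(\nu)\ge\log|\mA|+\frac1M\log f_M(y)$. Let $\mu$ be the uniform distribution on $\mA$. As in the proof of the Bretagnolle--Huber inequality~\cite{BH}, the inequalities of Cauchy--Schwarz and Jensen give
\[
2\sum_x\min\{\mu,\nu\}\ge\sum_x\min\{\mu,\nu\}\sum_x\max\{\mu,\nu\}\ge\Big(\sum_x\sqrt{\mu\nu}\Big)^2\ge e^{H(\nu)-\log|\mA|}\ge f_M(y)^{1/M}.
\]
The claim follows, because $\E_xh_x(y)=f_M(y)\sum_x\min\{\mu(x),\nu(x)\}$.
\end{proof}

We have $\E_{b\in\mA}f_1^\theta(b)=\widehat p_\mA(\theta)$ and $f_M^\theta=(f_1^\theta)^M$. Hence $\E_{b\in\mA}|f_M^\theta(b)|\ge n^{-4M}$. Choose complex numbers $g(b)$ of modulus $1$ with $g(b)f_M^\theta(b)\ge0$, and let
\[
\Gamma(y)=\E_{b\in\mA}\,g(b)\ee(\theta\ip yb).
\]
Then $|\Gamma|\le1$ and $\sum_yf_M(y)|\Gamma(y)|\ge n^{-4M}$. Let $P_x(y)$ be a complex number of modulus $h_x(y)$ with $P_x(y)\Gamma(y)\ge0$, so that
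\[
\E_{b\in\mA}|P_x^\theta(b)|\ge\big|\E_{b\in\mA}\,g(b)P_x^\theta(b)\big|=\sum_yh_x(y)|\Gamma(y)|.
\]
The support of $f_M$ has at most $(M+1)^n$ points. By Claim~\ref{claim:overlap} and the power mean inequality,
\begin{equation}\label{eq:P}
\E_{x,b\in\mA}|P_x^\theta(b)|\ge\frac12\sum_y\big(f_M(y)|\Gamma(y)|\big)^{1+1/M}\ge\frac12(M+1)^{-n/M}n^{-4(M+1)}\ge n^{-5\sqrt n}.
\end{equation}

Now define
\[
Q_x=\tfrac12\big(P_x*\widetilde P_x\big)^{*k},\qquad W=\big(f_{M-1}*\widetilde f_M\big)^{*k},\qquad R=\tfrac12\big(W+\widetilde W\big).
\]
Then $Q_x^\theta=\frac12|P_x^\theta|^{2k}$. This gives (ii), as $\sum_y|P_x(y)|\le1$, and it gives (iii) by~\eqref{eq:P} and convexity. Since $|P_x(y)|\le f_{M-1}(y-x)$ and $|\widetilde P_x|\le\widetilde f_M$, we have $|Q_x(y)|\le\frac12W(y-kx)$. Since $Q_x=\widetilde Q_x$, we also have $|Q_x(y)|=|Q_x(-y)|\le\frac12\widetilde W(y+kx)$. This proves (i).
\end{proof}

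\subsection{Fourier coefficients of a regular system}

\begin{lem}\label{lem:fourier}
Let $\mA\subset\mP[n]$ be regular, with $|\mA|\ge n^{91w}$. Let $\theta\in\R$, and suppose that $k\theta\equiv\lambda\pmod 1$ for some positive integer $k\le k_0$ and some $\lambda$ with $\frac1{2q}\le|\lambda|\le\frac1q$. Then $|\widehat p_\mA(\theta)|<n^{-4}$.
\end{lem}

We will show that if the conclusion fails, then a random character correlates on $\mA$ with a polynomial of degree $O(w)$. This bounds $|\mA|$ in terms of the dimension of the space of such polynomials, in the manner of the Frankl--Wilson theorem~\cite{FW}.

\begin{proof}
Suppose that $|\widehat p_\mA(\theta)|\ge n^{-4}$, and take $R$ and $Q_x$ from Lemma~\ref{lem:absorb}. These do not depend on $G$ or $J$.

Given $G$ and $j$, let $\Pi_j$ be the probability distribution on sequences $(x_1,\sigma_1,\dots,x_j,\sigma_j)$, with $x_i\in\mA$ and $\sigma_i\in\{\pm1\}$, whose weights are proportional to $e^{-\beta|u|^2}$. Here
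\[
z=\sum_{i=1}^j\sigma_ix_i\qquad\text{and}\qquad u=G-z.
\]
We estimate from both sides the following function of $G$ and $J$:
\[
I=\E_{\Pi_J}\E_{b\in\mA}\prod_{i=1}^JQ_{x_i}^\theta(b).
\]
By Lemma~\ref{lem:absorb}(ii), it lies in $[0,1]$.

\begin{claim}\label{claim:I}
$\E\log(1/I)\le w$.
\end{claim}

\begin{proof}
Put $\kappa=n^{-11k\sqrt n}$, and define
\[
\mA_b=\{x\in\mA:Q_x^\theta(b)\ge\kappa\},\qquad\mA^*=\{b\in\mA:|\mA_b|\ge\kappa|\mA|\}.
\]
If $b\notin\mA^*$, then $\E_xQ_x^\theta(b)\le2\kappa$. The average of $Q_x^\theta(b)$ over all $x$ and $b$ is at least $3\kappa$, by Lemma~\ref{lem:absorb}(iii). Hence $|\mA^*|\ge\kappa|\mA|$.

Under $\Pi_j$, the probability that $x_1,\dots,x_j$ all lie in $\mA_b$ is $Z_j(\mA_b)/Z_j(\mA)$. All terms in the definition of $I$ are nonnegative, so
\[
I\ge\kappa^{m+1}\,\E_{b\in\mA^*}\frac{Z_J(\mA_b)}{Z_J(\mA)}.
\]
By Jensen's inequality and~\eqref{eq:regular},
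\[
\E\log I\ge(m+1)\log\kappa+\E_{b\in\mA^*}\big(\Psi(\mA_b)-\Psi(\mA)\big)\ge(2m+1)\log\kappa.
\]
Finally, $m\le2q^2\log n$ and $k\le k_0$ give $3m\log(1/\kappa)\le66w/\log n\le w$.
\end{proof}

The second claim says that the remainder $u$ has small inner products with the members of $\mA$. Its proof compares $Z_{j+1}$ with $Z_j$, as in the cavity method of statistical mechanics~\cite{ASS}. Put
\[
Y_j=\log\E_{\Pi_j}\E_{b\in\mA}\cosh\big(2\beta\ip ub\big)\ge0.
\]

\begin{claim}\label{claim:Y}
$\E Y_J\le40w$.
\end{claim}

\begin{proof}
Separate the last set and the last sign in the sum defining $Z_{j+1}(\mA)$. This gives
\[
\frac{Z_{j+1}(\mA)}{|\mA|Z_j(\mA)}=\E_{\Pi_j}\E_{b\in\mA}\,e^{-\beta|b|^2}\cosh\big(2\beta\ip ub\big)\ge e^{Y_j-\beta n}.
\]
Multiply these inequalities for $0\le j<m$. As $Z_m(\mA)\le|\mA|^m$ and $Z_0(\mA)=e^{-\beta|G|^2}$, we get
\[
\sum_{j<m}Y_j\le\beta mn+\beta|G|^2.
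\]
Taking expectations and dividing by $m$ yields $\E Y_J\le2\beta n=40w$.
\end{proof}

Give the complex functions on $\mA$ the inner product $(f,f')=\E_{b\in\mA}f(b)\overline{f'(b)}$, with norm $\|\cdot\|_2$. Let $D=\lceil90w\rceil$, and let $\pr$ be the orthogonal projection onto the space of polynomials in $b_1,\dots,b_n$ of degree less than $D$. This space is spanned by multilinear monomials, so its dimension $\Delta$ is at most $(n+1)^{D-1}\le(n+1)^{90w}$. For $y\in\Z^n$, put
\[
\chi_y(b)=\ee(\ip{\lambda G+\theta y}b),\qquad X=\sum_yR^{*J}(y)\,\|\pr\chi_y\|_2 ,
\]
where $R^{*0}$ is the point mass at $0$.

\begin{claim}\label{claim:X}
$\E X\le(e\Delta/|\mA|)^{1/2}$.
\end{claim}

\begin{proof}
For $b,b'\in\mA$ we have
\[
\E\,\ee(\lambda\ip G{b-b'})=\exp\big(-2\pi^2\lambda^2m|b-b'|^2\big)\le n^{-|b-b'|^2},
\]
because $\lambda^2m\ge\frac14\log n$. For fixed $b$, the right-hand side sums over $b'\in\{0,1\}^n$ to $(1+1/n)^n\le e$. Hence, for any fixed $y$ and any fixed $f$ with $\|f\|_2=1$,
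\[
\E|(\chi_y,f)|^2\le\frac1{|\mA|^2}\sum_{b,b'\in\mA}\frac{|f(b)|^2+|f(b')|^2}2\,n^{-|b-b'|^2}\le\frac e{|\mA|}.
\]
Summing over an orthonormal basis of the polynomial space gives $\E\|\pr\chi_y\|_2^2\le e\Delta/|\mA|$. The claim follows by Cauchy--Schwarz and the independence of $G$ and $J$.
\end{proof}

The last claim connects the three quantities.

\begin{claim}\label{claim:upper}
For all values of $G$ and $J$ we have $I\le X+\sqrt2\,e^{Y_J/2-D}$.
\end{claim}

\begin{proof}
Fix a sequence $(x_1,\sigma_1,\dots,x_J,\sigma_J)$, and let $Q=Q_{x_1}*\dots*Q_{x_J}$. By Lemma~\ref{lem:absorb}(i), we have $|Q(y)|\le R^{*J}(y-kz)$ for all $y$. Therefore
\[
\E_{b\in\mA}\prod_{i=1}^JQ_{x_i}^\theta(b)=\sum_yQ(y)\,\E_{b\in\mA}\ee(\theta\ip yb)\le\sum_yR^{*J}(y)\,\big|\E_{b\in\mA}\ee(\theta\ip{y+kz}b)\big|.
\]
Let $\phi_u(b)=\ee(\lambda\ip ub)$. Since $\ip zb$ is an integer, $k\theta\equiv\lambda\pmod1$ and $z=G-u$, we have
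\[
\ee(\theta\ip{y+kz}b)=\chi_y(b)\overline{\phi_u(b)}.
\]
Both $\chi_y$ and $\phi_u$ have norm $1$, so $|(\chi_y,\phi_u)|\le\|\pr\chi_y\|_2+\|\phi_u-\pr\phi_u\|_2$. Averaging over $\Pi_J$ gives
\begin{equation}\label{eq:split}
I\le X+\E_{\Pi_J}\|\phi_u-\pr\phi_u\|_2.
\end{equation}

For real $\xi$, the Taylor polynomial of $\ee(\lambda\xi)$ of degree $D-1$ differs from it by at most
\[
\frac{(2\pi|\lambda\xi|)^D}{D!}\le e^{-D}\frac{(\beta|\xi|)^D}{D!}\le e^{-D+\beta|\xi|},
\]
where we used $2\pi e|\lambda|\le20/q=\beta$. Substituting $\xi=\ip ub$ turns the Taylor polynomial into a polynomial in $b$ of degree less than $D$. It follows that
\[
\|\phi_u-\pr\phi_u\|_2^2\le2e^{-2D}\,\E_{b\in\mA}\cosh\big(2\beta\ip ub\big).
\]
By Cauchy--Schwarz, the last term in~\eqref{eq:split} is at most $\sqrt2\,e^{Y_J/2-D}$.
\end{proof}

The random variables $\log(1/I)$, $Y_J$ and $X$ are nonnegative. By Markov's inequality, each exceeds four times its bound in Claims~\ref{claim:I}--\ref{claim:X} with probability at most $1/4$. So for some values of $G$ and $J$ none of them does, and Claim~\ref{claim:upper} gives
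\[
e^{-4w}\le4\,(e\Delta/|\mA|)^{1/2}+\sqrt2\,e^{80w-90w}.
\]
Since $w\ge1$, the last term is at most $\frac12e^{-4w}$. Hence
\[
|\mA|\le64\,e^{1+8w}(n+1)^{90w}<n^{91w},
\]
contrary to our assumption.
\end{proof}

\subsection{Choosing the short list}

We can now prove~\eqref{eq:list} for all large regular systems at once.

\begin{lem}\label{lem:list}
Every $L\subset\{0,\dots,n\}$ has a subset $L_0$, with $|L_0|\le5q^4\sqrt n\log^3n$, such that~\eqref{eq:list} holds for every regular $\mA\subset\mP[n]$ with $|\mA|\ge n^{91w}$.
\end{lem}

\begin{proof}
Fix a prime $N$ with $n<N\le2n$, and let
\[
\Theta=\big\{j\in\{0,\dots,N-1\}:\|vj/N\|<1/k_0\text{ for some }v\in[q]\big\}.
\]
Multiplication by any $v\in[q]$ permutes the residues modulo $N$. As $k_0\le n$, this gives
\[
|\Theta|\le q\Big(\frac{2N}{k_0}+1\Big)\le\frac{5qn}{k_0}=5q^4\sqrt n\log^3n.
\]

Let $\mA$ be as in the statement, let $j\notin\Theta$, and put $\theta=j/N$. By Dirichlet's theorem there is a $v\in[q]$ with $\|v\theta\|\le1/q$. By the definition of $\Theta$, we also have $\|v\theta\|\ge1/k_0$. Let $l=\lfloor1/(q\|v\theta\|)\rfloor\ge1$ and $k=lv$. Then $k\le1/\|v\theta\|\le k_0$, and $k\theta$ is congruent modulo $1$ to a number of absolute value $l\|v\theta\|\in[\frac1{2q},\frac1q]$. Lemma~\ref{lem:fourier} now shows that $|\widehat p_\mA(j/N)|<n^{-4}$.

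Let $V$ be the complex span of the functions $t\mapsto\ee(-jt/N)$ with $j\in\Theta$. This space does not depend on $\mA$. For $0\le t\le n$, Fourier inversion reads
\[
p_\mA(t)=\frac1N\sum_{j=0}^{N-1}\widehat p_\mA(j/N)\,\ee(-jt/N).
\]
Keeping only the terms with $j\in\Theta$, we obtain a function $f\in V$ with $|p_\mA(t)-f(t)|\le n^{-4}$ for all $0\le t\le n$.

It remains to choose $L_0$, which we do as in Auerbach's lemma. We may assume that $L\neq\varnothing$. The evaluations at the points of $L$ are linear functionals on $V$, and they span a space of some dimension $d\le|\Theta|$. Fix a basis of that space. Let $L_0$ consist of $d$ points of $L$ whose evaluations have a determinant, in this basis, of the largest possible modulus. By Cramer's rule, the evaluation at any $t\in L$ is a linear combination of the evaluations at $L_0$ with coefficients of modulus at most $1$. Thus $|f(t)|\le\sum_{t'\in L_0}|f(t')|$ for all $f\in V$, and so
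\[
p_\mA(t)\le\sum_{t'\in L_0}p_\mA(t')+(|L_0|+1)n^{-4}.
\]
Since $|L_0|\le n+1$, this implies~\eqref{eq:list}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Take $L_0$ from Lemma~\ref{lem:list} and $\mA$ from Lemma~\ref{lem:weight}(iii). By Lemma~\ref{lem:weight}(i), we have $|\mA|\ge e^{-80w}|\mF|\ge n^{91w}$, so Lemma~\ref{lem:list} applies to $\mA$.
\end{proof}

\section{Weak delta-systems in large set systems}\label{sec:weak}

We now run the standard neighbourhood argument for Ramsey's theorem, using only the colours in $L_0$. The system has to be pruned after every step. We therefore follow the weight $\omega$, which pruning does not decrease, instead of the size.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $F(n,r)\le2^n$, by taking $C$ large we may assume that $n\ge n_0$ and that
\[
q=\Big\lfloor\frac{n^{1/10}}{r^{1/5}\log n}\Big\rfloor
\]
is at least $1$. Use the notation of Section~\ref{sec:regular} with this $q$. We have $100w\log n\le200\,r^{1/5}n^{9/10}\log^2n$. So it is enough to find a weak delta-system of size $r$ in any $\mF\subset\mP[n]$ with $|\mF|\ge n^{100w}$.

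Apply Lemma~\ref{lem:list} with $L=\{0,\dots,n\}$ to obtain $L_0$.

\begin{claim}\label{claim:step}
If $\mA$ is regular and $|\mA|\ge n^{91w}$, then there are $a\in\mA$ and $t\in L_0$ such that at least $n^{-3}|\mA|$ sets $b\in\mA\setminus\{a\}$ satisfy $|a\cap b|=t$.
\end{claim}

\begin{proof}
Some value of $p_\mA$ is at least $1/(n+1)$. By~\eqref{eq:list}, the set $L_0$ is non-empty and contains a $t$ with
\[
p_\mA(t)\ge\frac1{n+1}\Big(\frac1{n+1}-\frac1{n^2}\Big)\ge2n^{-3}.
\]
By averaging, some $a\in\mA$ meets at least $2n^{-3}|\mA|$ members of $\mA$ in exactly $t$ points. As $|\mA|\ge n^3$, at least half of these members differ from $a$.
\end{proof}

Let $S=r|L_0|$. The choice of $q$ gives $rq^5\le\sqrt n/\log^5n$, and hence
\begin{equation}\label{eq:steps}
3S\le15\,rq^4\sqrt n\log^3n\le\frac{15w}{\log^2n}\le w.
\end{equation}
We construct regular systems $\mF\supset\mA_1\supset\mA_2\supset\cdots$ with
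\begin{equation}\label{eq:invariant}
\omega(\mA_i)\ge\log|\mF|-6(i-1)\log n .
\end{equation}
The system $\mA_1$ is provided by parts (i) and (iii) of Lemma~\ref{lem:weight}. Suppose that $\mA_i$ has been found, where $i\le S$. By Lemma~\ref{lem:weight}(i), \eqref{eq:steps} and~\eqref{eq:invariant},
\[
\log|\mA_i|\ge100w\log n-2w\log n-80w\ge91w\log n.
\]
Claim~\ref{claim:step} therefore gives $a_i\in\mA_i$ and $t_i\in L_0$ such that
\[
\mB_i=\{b\in\mA_i\setminus\{a_i\}:|a_i\cap b|=t_i\}
\]
has at least $n^{-3}|\mA_i|$ members. By Lemma~\ref{lem:weight}(ii), we have $\omega(\mB_i)\ge\omega(\mA_i)-6\log n$. By Lemma~\ref{lem:weight}(iii), there is then a regular $\mA_{i+1}\subset\mB_i$ satisfying~\eqref{eq:invariant} with $i+1$ in place of $i$.

This produces distinct sets $a_1,\dots,a_S\in\mF$ with $|a_i\cap a_j|=t_i$ whenever $i<j$. As $S=r|L_0|$, some $r$ of the numbers $t_i$ are equal. The corresponding sets form a weak delta-system.
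\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Represent a word $x\in[s]^n$ by the subset $\{(i,x_i):i\in[n]\}$ of a ground set of size $sn$. Two words at Hamming distance $d$ give sets with exactly $n-d$ common elements. So weak delta-systems correspond to equidistant collections of words. Let $r=\lfloor c\sqrt n/\log^{10}n\rfloor$. If $c$ is small enough in terms of $s$ and $\varepsilon$, then Theorem~\ref{thm:main} gives $F(sn,r)<(1+\varepsilon)^n$ for large $n$.
\end{proof}

\section{Final Remarks and Open Problems}\label{sec:final}

Theorem~\ref{thm:main} determines the exponential growth rate of $F(n,r)$, but not the order of $\log F(n,r)$.

\begin{qn}
Is there a constant $\alpha$ such that $F(n,3)=\exp(n^{\alpha+o(1)})$? If so, what is its value?
\end{qn}

By~\eqref{eq:lower} and Theorem~\ref{thm:main}, any such $\alpha$ lies between $1/3$ and $9/10$. We have no reason to think that $9/10$ is the truth. However, our bound on $|L_0|$ exceeds $\sqrt n$ even when $q$ is constant, so the present argument cannot reach an exponent below $1/2$.

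One can also fix the size of the system and ask for the largest weak delta-system in it. By Fisher's inequality, a weak delta-system in $\mP[n]$ has at most $n+1$ members. For systems of exponential size, Theorem~\ref{thm:main} guarantees $n^{1/2-o(1)}$ members.

\begin{qn}
Let $\varepsilon>0$ be fixed. Does every $\mF\subset\mP[n]$ with $|\mF|\ge(1+\varepsilon)^n$ contain a weak delta-system of size $n^{1-o(1)}$?
\end{qn}

Finally, the uniform problem of Erd\H{o}s, Milner and Rado~\cite{EMR} asks whether a system of $k$-element sets with no weak delta-system of size $r$ has at most $C_r^k$ members, whatever the ground set. For fixed $r$ and $\varepsilon>0$, Theorem~\ref{thm:main} gives the stronger bound $e^{o(k)}$ when the ground set has at most $k^{10/9-\varepsilon}$ points. It does not answer the question in general. One obstacle is inequality~\eqref{eq:P}, which relies on sums of many members taking few values, and this fails on a large ground set.

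\end{document}
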